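\documentclass[leqno]{article}
\usepackage{amsmath,amsthm,amssymb,indentfirst}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hq}{\mathbb H}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{A polynomial Bogolyubov theorem\\ for compact simple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a compact connected simple Lie group, and $A$ a subset of Haar
measure $\alpha>0$. We prove that $(AA^{-1})^C$ contains a closed connected
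subgroup of codimension at most $C\log(1/\alpha)$, where $C$ is an absolute
constant. In $\SO(n)$, $\SU(n)$ and $\Sp(n)$, the subgroup can be taken to
be the stabilizer of at most $Cn^{-1}\log(1/\alpha)$ vectors. There is no
restriction on $\alpha$, and the bound is sharp up to the value of $C$.

We deduce a dimension-free description of large approximate subgroups.
An appendix proves the projection lemma on which the argument rests.
\end{abstract}

\section{Introduction, conventions, and three lemmas on thick sets.}
\label{S.thick}

The polynomial Bogolyubov conjecture predicts that if $A\subseteq\F_2^n$ has
density $\alpha$, then a sum of boundedly many copies of $A$ contains a
subspace of codimension $O(\log(1/\alpha))$. It remains open, but Evra,
Kindler and Lifshitz \cite{EKL} have proved its analog for
$\mathrm{SL}_n(\F_q)$, and Keevash and Lifshitz \cite{KL} its analog for
alternating groups in the range $\alpha\geq\exp(-n^{1-\eps})$.
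For compact Lie groups of large rank $n$, Ellis, Kindler, Lifshitz and
Minzer \cite{EKLM} study how fast a set of measure at least $e^{-cn}$
generates the group. Far below that threshold, bounded products need not
cover the group, and the problem becomes that of finding a large subgroup in
them. We solve this problem for every $\alpha$, in
Theorems~\ref{T.classical} and~\ref{T.all}.

The main task is to find a subgroup $\SO(\delta n)$, $\SU(\delta n)$ or
$\Sp(\delta n)$ when $\alpha$ is as small as $\exp(-\theta n^2)$.
In \S\ref{S.corners} we show that a suitable corner of a bounded product of
elements of $AA^{-1}$ can be prescribed exactly. In \S\ref{S.main} we use
this to prescribe the action of such a product on a large subspace.
The lemmas of this section will then finish the proof.

Let $\F$ be $\R$, $\C$ or $\Hq$. Until Theorem~\ref{T.all}, $G$ will be the
corresponding group $\SO(n)$, $\SU(n)$ or $\Sp(n)$, acting on the right
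vector space $\F^n$. For a subspace $V$, we write $\Pi_V$ for the orthogonal
projection onto $V$, and $G(V)$ for the group of elements of $G$ fixing
$V^\perp$ pointwise. Haar probability measures are written $\mu$, and
$[g,h]=ghg^{-1}h^{-1}$. The operator, Hilbert--Schmidt and trace norms are
$\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$. An \emph{isometry} is a matrix
with orthonormal columns. The letters $c$, $C$ denote positive absolute
constants, which may change from line to line.

We need some standard estimates; see \cite[Chapter~5]{Me} and \cite{Ve}.
If $d\geq3$, and $f$ is a $1$-Lipschitz function on the unit sphere of $\R^d$
or on $(G(\F^d),\|\cdot\|_2)$, then for $t\geq0$,
\begin{equation}\label{x.conc}
\Prob(f\geq\E f+t)\leq e^{-cdt^2}.
\end{equation}
If $\Gamma$ is a $p\times q$ matrix of independent standard real Gaussians,
$g$ is uniform in $G(\F^d)$, and $\Pi,\Pi'$ are orthogonal projections of
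rank at most $s$, then
\begin{equation}\label{x.norms}
\E\|\Gamma\|^2\leq(\sqrt p+\sqrt q)^2+1,\qquad
\E\|\Pi g\Pi'\|\leq C\sqrt{s/d}.
\end{equation}
We also use the Hoffman--Wielandt inequality: the eigenvalues of unitary
matrices $a,z$ can be matched so that the squared distances have sum at most
$\|a-z\|_2^2$. (For this purpose quaternionic matrices are viewed as complex
matrices of twice the size.) Finally, by Got\^o's theorem \cite{Go}, every
element of a compact connected semisimple Lie group is a commutator.

\begin{definition}\label{D.thick}
A compact set $W\subseteq G$ with $1\in W=W^{-1}$ is \emph{$K$-thick} if,
for every closed subgroup $H$, the set $W\cap H$ has measure at least
$e^{-K}$ in $H$. A subspace $V$ is \emph{full} for a set $U\subseteq G$ if
each element of $G(V)$ agrees on $V$ with some element of $U$.
\end{definition}

We shall say that a statement holds \emph{for all very thick} $W$ if it holds
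whenever $n\geq n_0$ and $W$ is $\theta n^2$-thick, where $\theta>0$ and
$n_0$ depend only on the constants named in the statement. In proving such a
statement, $o(1)$ denotes a quantity that can be made as small as we wish by
the choice of $\theta$ and $n_0$.

\begin{lemma}\label{L.thick}
If $A$ is compact and $\mu(A)\geq e^{-K}$, then $AA^{-1}$ is $K$-thick.
If $W$ is $K$-thick and $\dim V=d\geq3$, then for each $z\in G(V)$ there is
$a\in W^2\cap G(V)$ with $\|a-z\|_2^2\leq CK/d$.
\end{lemma}
\begin{proof}
The average over $x\in G$ of the measure of $B=H\cap Ax$ in $H$ is $\mu(A)$,
and $BB^{-1}\subseteq AA^{-1}\cap H$. This gives the first assertion.
For the second, let $B=W\cap G(V)$, and let $f$ be the distance to $B$.
Since $B$ and $zB$ have measure at least $e^{-K}$, applying (\ref{x.conc}) to
$-f$ and to $f$ gives $\E f\leq\sqrt{K/cd}$ and
$\min_{zB}f\leq2\sqrt{K/cd}$. If $b,b'\in B$ are such that $\|b-zb'\|_2$ is
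this minimum, take $a=bb'^{-1}$.
\end{proof}

The next two lemmas adapt the arguments with full moieties used for infinite
symmetric groups by Macpherson and Neumann \cite[Lemma~2.3]{MN} and, with a
count of the factors, by Bergman \cite[Lemma~2]{Be}. The double commutator
in the first is a familiar device; cf.~\cite{BIP}.

\begin{lemma}\label{L.full}
Fix $\delta>0$. For all very thick $W$, if a subspace $V$ of dimension
$d\geq\delta n$ is full for $W^\ell$, then $G(V_0)\subseteq W^{8\ell+8}$ for
some $V_0$ of dimension at least $d/7$.
\end{lemma}
\begin{proof}
Let $z\in G(V)$ permute an orthonormal basis of $V$ in $\lfloor d/3\rfloor$
cycles of length $3$. Lemma~\ref{L.thick} gives $t\in W^2\cap G(V)$ with
$\|t-z\|_2^2=o(1)d$. So for each cube root of $1$, a proportion $1/3-o(1)$ of
the eigenvalues of $t|_V$ lie within $1/10$ of it.

We claim that $V$ contains at least $d/7$ mutually orthogonal $t$-invariant
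subspaces, each containing a unit vector $x$ with $x^*tx=0$. If $\F\neq\R$,
diagonalize $t$ with complex eigenvalues, noting that over $\Hq$ any
eigenvalue may be replaced by its conjugate. Group the eigenvectors into
triples having one eigenvalue near each cube root of $1$. Then $0$ is a
convex combination of the three eigenvalues, which yields $x$.
If $\F=\R$, decompose $V$ into invariant lines and planes, and pair each
piece whose eigenvalues are near $1$ with a plane rotated by about $2\pi/3$.
On their sum, $x^*tx$ takes both signs.

The span $V_0$ of these vectors satisfies $tV_0\perp V_0$. For
$h,h'\in G(V_0)$, the element $th^{-1}t^{-1}$ therefore centralizes $G(V_0)$,
whence $[h,h']=[[h,t],h']$. This is a product of four $G(V)$-conjugates of
$t^{\pm1}$. As $t$ is trivial on $V^\perp$, fullness puts each such conjugate
in $W^{2\ell+2}$. Now apply Got\^o's theorem.
\end{proof}

\begin{lemma}\label{L.grow}
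For each $\delta>0$ there is an integer $C_\delta$ with the following
property. If $n\geq C_\delta$, $W$ is $K$-thick, and $G(P)\subseteq W^m$ for
a subspace $P$ of dimension at least $\delta n$, then
$G(V)\subseteq W^{C_\delta m}$ for some $V$ with $\codim V\leq C_\delta K/n$.
\end{lemma}
\begin{proof}
Let $p=\dim P$, and let $D\perp P$ have dimension $d\leq\beta p$. Here
$\beta\leq1/3$ is an absolute constant, chosen by (\ref{x.norms}) so that
$\E\|\Pi_Dg\Pi_D\|\leq1/4$ for $g$ uniform in $G(P\oplus D)$. We shall find
$D'\subseteq D$ with
\begin{equation}\label{x.step}
\dim D-\dim D'\leq CK/p,\qquad G(P\oplus D')\subseteq W^{5m+4}.
\end{equation}
The lemma follows on splitting $P^\perp$ into $O(1/\delta)$ orthogonal pieces
$D$ and treating them one after another.

The Euclidean norm of the $j$ largest singular values of $\Pi_Dg\Pi_D$ is a
$1$-Lipschitz function of $g$, with mean at most $\sqrt j/4$. So the
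probability that $j$ singular values exceed $1/\sqrt2$ is at most $e^{-cpj}$.
Hence for some $g\in W\cap G(P\oplus D)$, at most $CK/p$ of them do so.
Put $P'=gP$, so that $G(P')\subseteq W^{m+2}$. Since
$\Pi_D\Pi_{P'}\Pi_D=\Pi_D-(\Pi_Dg\Pi_D)(\Pi_Dg\Pi_D)^*$, this operator has at
least $d-CK/p$ orthonormal eigenvectors $x_i$ with eigenvalues
$\lambda_i^2\geq1/2$. Let $D'$ be their span.

The vectors $e_i=\lambda_i^{-1}\Pi_{P'}x_i$ are orthonormal, are orthogonal
to $P\cap P'$, and satisfy $\Pi_De_i=\lambda_ix_i$. Since
$\dim(P\cap P')\geq p-d>d$, we can choose equally many orthonormal vectors
$e_i'\in P\cap P'$. Let $h\in G(P')$ rotate each pair $(e_i,e_i')$ through an
angle with cosine $1-\lambda_i^{-2}\in[-1,0]$. Then
$hx_i=x_i+\lambda_i(he_i-e_i)$, so $\Pi_Dhx_i=0$. Thus $D'\subseteq h^{-1}P$.
The space $P_1=P\cap h^{-1}P$ has dimension greater than $d$, and
\[G(P_1\oplus D')\subseteq h^{-1}G(P)h\subseteq W^{3m+4}.\]

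Given $f\in G(P\oplus D')$, choose $a\in G(P)$ carrying $\Pi_P(fD')$ into
$P_1$. Then $afD'\subseteq P_1\oplus D'$, so for some
$b\in G(P_1\oplus D')$ the element $baf$ fixes $D'$ pointwise, that is, lies
in $G(P)$. This proves (\ref{x.step}).
\end{proof}

\section{Prescribing a corner of a product.}\label{S.corners}

Let $M$ be the space of real $N\times r$ matrices, with inner product
$\langle x,y\rangle=\tr x^Ty$. The gradient of a function on $M$ is again an
$N\times r$ matrix, so it has an operator norm. For $\psi$ in the Sobolev
space $H^1(M)$, with unitary Fourier transform $\hat\psi$, put
\[
\mathcal E(\psi)=\int\|y\|^2\,|\psi(y)|^2\,dy
+\int\|\xi\|^2\,|\hat\psi(\xi)|^2\,d\xi .
\]
If $\int|\psi|^2=1$, the uncertainty principle, applied to one column, gives
$\mathcal E(\psi)\geq N$. The following lemma says that any large set has a
linear image carrying a near-minimizer. Its proof is deferred
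to \S\ref{S.app}.

\begin{lemma}[{\rm see \S\ref{S.app}}]\label{L.proj}
For every $\eps\in(0,1)$ there are $\gamma,\theta>0$ with the following
property. Let $N$ be sufficiently large, $N\leq\gamma n$ and
$1\leq r\leq\gamma N$, and let $B\subseteq\SO(n)$ be compact, with
$\mu(B)\geq e^{-\theta n^2}$. Then there are a real $N\times n$ matrix $u$
with $\|u\|^2\leq Cn/\eps$, a real $n\times r$ isometry $v$, and a
nonnegative $\psi\in H^1(M)$ supported in $uBv$, such that
\begin{equation}\label{x.psi}
\textstyle\int\psi^2=1,\qquad \mathcal E(\psi)\leq(1+\eps)N.
\end{equation}
\end{lemma}

The standard Gaussian density on $M$ satisfies $\nabla F+yF=0$. From two
functions as in (\ref{x.psi}) we can make a density that nearly satisfies
this equation. It is essential that the error be measured in operator norm.

\begin{lemma}\label{L.score}
Let $\eps>0$ be sufficiently small, $N$ large in terms of $\eps$, and
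$r\leq\eps^2N$. Let $\psi_1,\psi_2\in H^1(M)$ be nonnegative, compactly
supported, and satisfy {\rm(\ref{x.psi})}. Then there are $O\in\SO(N)$ and a
probability density $F\in W^{1,1}(M)$, supported in
$\supp\psi_1+O\supp\psi_2$, such that
\begin{equation}\label{x.score}
\supp F\subseteq\{y:\|y\|\leq4\sqrt N\},\qquad
\int\|\nabla F+yF\|\,dy\leq\sqrt N/200 .
\end{equation}
\end{lemma}
\begin{proof}
For $p,q\in M$ let $\omega(p,q)$ be the norm of the product of the orthogonal
projections onto their column spaces. For all $a\in\R^r$ we have
\begin{equation}\label{x.angle}
(1-\omega)(|pa|^2+|qa|^2)\leq|(p\pm q)a|^2\leq(1+\omega)(|pa|^2+|qa|^2).
\end{equation}
If $O$ is uniform in $\SO(N)$, then by (\ref{x.conc}) and (\ref{x.norms}),
\begin{equation}\label{x.twist}
\E\,\omega(p,Oq)\leq C\eps,\qquad \Prob(\omega(p,Oq)>1/2)\leq e^{-cN}.
\end{equation}

Fix $O$ for the moment, and replace $\psi_2(y)$ by $\psi_2(O^{-1}y)$. Let
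$Y_i$ and $\xi_i$ $(i=1,2)$ be independent, with densities $\psi_i^2$ and
$|\hat\psi_i|^2$, and put $R_i=Y_i+(\nabla\psi_i/\psi_i)(Y_i)$. The effect of
$O$ is to multiply $Y_2$, $R_2$ and $\xi_2$ on the left. Note that
$\E\|R_i\|_2^2\leq2r\,\mathcal E(\psi_i)\leq4rN$.

The sum $Z=Y_1+Y_2$ has density $F_0=\psi_1^2*\psi_2^2\in W^{1,1}$.
Differentiating either factor, as in the proof of Stam's inequality
\cite{St}, and averaging the two results, we obtain
\begin{equation}\label{x.stam}
\int\|\nabla F_0+yF_0\|=\E\,\bigl\|\,\E[R_1+R_2\mid Z]\,\bigr\|.
\end{equation}

We first estimate $R_1-R_2$. Given $Z=z$, the difference $X=Y_1-Y_2$ has
density proportional to $H^2$, where
$H(x)=\psi_1(\frac{z+x}2)\,\psi_2(\frac{z-x}2)$. For almost every $z$ we have
$H\in H^1$ and $R_1-R_2=X+2(\nabla H/H)(X)$. For a unit vector $a$,
integration by parts and Plancherel's theorem give
\[
\int|(xH+2\nabla H)a|^2
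=\int|xa|^2H^2+4\int|\eta a|^2|\hat H(\eta)|^2-2N\int H^2 .
\]
Bound $|xa|$ and $|\eta a|$ by $\|x\|$ and $\|\eta\|$, and then integrate
over $z$. Under the resulting measure, $\eta$ is distributed as
$(\xi_1-\xi_2)/2$. So
$m(Z)=\sup_{|a|=1}\E[\,|(R_1-R_2)a|^2\mid Z]$ satisfies
\[\E\,m(Z)\leq\E\|Y_1-Y_2\|^2+\E\|\xi_1-\xi_2\|^2-2N.\]
By (\ref{x.psi}), (\ref{x.angle}) and (\ref{x.twist}), the average of the
right side over $O$ is at most $C\eps N$.

When $\omega(R_1,R_2)\leq1/2$, (\ref{x.angle}) gives
$|(R_1+R_2)a|^2\leq3|(R_1-R_2)a|^2$ for all $a$. Otherwise we use the bound
$2\|R_1\|_2^2+2\|R_2\|_2^2$. By (\ref{x.twist}), the square of
(\ref{x.stam}) therefore has average over $O$ at most
$C\eps N+16rNe^{-cN}$. Choose $O$ so that (\ref{x.stam}) is at most
$C\sqrt{\eps N}$.

Finally, $\E\|Z\|^2\leq4(1+\eps)N$, so $\|Z\|\leq3\sqrt N$ with probability
at least $1/2$. Let $\chi(y)=\min\{1,(4-\|y\|/\sqrt N)_+\}$, for which
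$\|\nabla\chi\|\leq N^{-1/2}$, and put $F=\chi F_0/\int\chi F_0$. The
integral in (\ref{x.score}) is at most $2(C\sqrt{\eps N}+N^{-1/2})$, which is
small enough.
\end{proof}

We now pass from an estimate to exact solutions of an equation. Informally,
we run a stationary diffusion for each of four densities, and correlate the
noises so that they cancel in a certain quadratic expression, while their
covariation pushes that expression toward a chosen target. Steering by
covariation is known from couplings of L\'evy areas \cite{BCK}. We give the
argument in dual form, which needs no stochastic calculus.

\begin{lemma}\label{L.ball}
Let $F_1,\dots,F_4\in W^{1,1}(M)$ be probability densities satisfying
{\rm(\ref{x.score})}. Let $b$ be a real $N\times N$ matrix with $\|b\|\leq2$
and $\tr b\geq N/2$, and $\tau$ an $r\times N$ matrix with $\tau\tau^T=1$.
Then every real $r\times r$ matrix $t$ with $\|t\|\leq1/8$ has the form
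\[
Z(y_1,\dots,y_4)=N^{-1}y_1^Tb\,y_2+8N^{-1/2}\tau(y_3+y_4),
\qquad y_i\in\supp F_i .
\]
\end{lemma}
\begin{proof}
Suppose not, so that $\|Z-t\|\geq\rho>0$ on $\prod_i\supp F_i$. Let $\Psi$ be
the convolution of the operator norm with an even smooth probability density
supported where $\|x\|\leq\rho/2$. Then $\Psi$ is smooth and convex,
$\Psi(x)\geq\|x\|$ and $\Psi(0)\leq\rho/2$. Hence
\begin{equation}\label{x.Psi}
\|\nabla\Psi\|_1\leq1,\qquad
\langle\nabla\Psi(x),x\rangle\geq\Psi(x)-\Psi(0)\geq\|x\|/2
\quad\text{if }\|x\|\geq\rho .
\end{equation}

Let $\Omega\subseteq M$ be a closed ball containing all the supports in its
interior, and put $\Phi=\Psi(Z-t)$. By Kantorovich duality for several
marginals \cite{Ke}, there are a probability measure $\pi$ on $\Omega^4$ with
marginal densities $F_i$, and bounded functions $\varphi_i$ on $\Omega$, such
that $\sum_i\varphi_i(y_i)\leq\Phi$ everywhere, with equality $\pi$-almost
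everywhere. Replace each $\varphi_i$ in turn by the infimum of
$\Phi-\sum_{j\neq i}\varphi_j$ over the other variables. This preserves these
properties, and makes the $\varphi_i$ Lipschitz and semiconcave.

By Aleksandrov's theorem \cite[Chapter~6]{EG}, each $\varphi_i$ is twice
differentiable almost everywhere. So at $\pi$-almost every point all four are
twice differentiable, and $\Phi-\sum\varphi_i$ has an interior minimum. Fix
such a point. There $\nabla\varphi_i=\nabla_{y_i}\Phi$, so by (\ref{x.score})
and (\ref{x.Psi}),
\begin{equation}\label{x.grad}
\|\nabla\varphi_i\|_1\leq8/\sqrt N .
\end{equation}
Moreover $\sum_iD^2\varphi_i[\zeta_i,\zeta_i]\leq D^2\Phi[\zeta,\zeta]$ for
every $\zeta=(\zeta_1,\dots,\zeta_4)\in M^4$. We apply this to a Gaussian
$\zeta$, chosen as follows.

Put $x=Z-t$ and $d=-x/\|x\|$. Let $\zeta_1,\zeta'$ be independent standard
Gaussians in $M$, and $\zeta_2=\zeta_1d+\zeta'(1-d^Td)^{1/2}$. Then $\zeta_2$
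is standard, and $\E\,\zeta_1^Tb\,\zeta_2=(\tr b)\,d$. The Gaussian matrix
$\Lambda=N^{-1}(\zeta_1^Tb\,y_2+y_1^Tb\,\zeta_2)$ has standard deviation at
most $16/\sqrt N$ in each direction of Hilbert--Schmidt norm $1$. So
$\Xi=-\frac{\sqrt N}{16}\tau^T\Lambda$ has covariance at most the identity.
Take a centered Gaussian $\Xi'$, independent of $(\zeta_1,\zeta')$, such that
$\zeta_3=\Xi+\Xi'$ and $\zeta_4=\Xi-\Xi'$ each have covariance twice the
identity.

The first derivative of $Z$ in the direction $\zeta$ is
$\Lambda+16N^{-1/2}\tau\,\Xi=0$, and the second is
$2N^{-1}\zeta_1^Tb\,\zeta_2$. With weights $(w_i)=(1,1,2,2)$, taking
expectations therefore gives
\[
\sum_iw_i\,\Delta\varphi_i\leq
\frac{2\tr b}N\,\langle\nabla\Psi(x),d\rangle\leq-\frac12 .
\]
By the homogeneity of the two terms of $Z$,
\[
\sum_iw_i\langle y_i,\nabla\varphi_i\rangle
=2\langle\nabla\Psi(x),Z\rangle\geq2\langle\nabla\Psi(x),t\rangle
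\geq-\frac14 .
\]
Subtracting and integrating against $\pi$, we get
\begin{equation}\label{x.neg}
\sum_iw_i\int(\Delta\varphi_i-\langle y,\nabla\varphi_i\rangle)F_i
\leq-\frac14 .
\end{equation}

On the other hand, the singular part of the distributional Laplacian of a
semiconcave function is nonpositive, and we have
$\int F_i\,\Delta\varphi_i\geq-\int\langle\nabla\varphi_i,\nabla F_i\rangle$.
(To see this, mollify $\varphi_i$ and use Fatou's lemma; the mollified
Laplacians are uniformly bounded above.) Since $\nabla F_i=0$ almost
everywhere on $\{F_i=0\}$, (\ref{x.score}) and (\ref{x.grad}) show that each
integral in (\ref{x.neg}) is at least
$-\int\langle\nabla\varphi_i,\nabla F_i+yF_i\rangle\geq-1/25$.
The sum is then at least $-6/25>-1/4$, a contradiction.
\end{proof}

It remains to realize $Z$ as a corner of a single short word. Sums and
products of corners are handled in a similar way in the theory of block
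encodings \cite{GSLW}.

\begin{lemma}\label{L.corner}
There are absolute constants $\delta,\kappa>0$ such that for all very thick
$W$ one can find an even $r\geq\delta n$ and isometries $P,Q:\F^r\to\F^n$
with the following property. Every $r\times r$ matrix $y$ over $\F$ with
$\|y-\frac12\|\leq\kappa$ equals $P^*gQ$ for some $g\in W^{36}$.
\end{lemma}
\begin{proof}
Let $n_1=\lfloor n/45\rfloor$. Fix $\eps$ as in Lemma~\ref{L.score} and
$\gamma\leq\eps^2$ as in Lemma~\ref{L.proj}. Put
$N=\lfloor\gamma n_1\rfloor$, and let $r$ be the largest even integer not
exceeding $\gamma N$. We work at first in $\SO(n)\subseteq G$. Split $\R^n$
into five coordinate blocks of dimension at least $9n_1$.

Write one of the blocks as $E_1\oplus\dots\oplus E_5$, with $\dim E_i=2n_1$
for $i\leq4$. For each $i\leq4$, apply Lemma~\ref{L.proj} to the
intersections of $W$ with the rotation groups of the two halves of $E_i$, and
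then apply Lemma~\ref{L.score}. We obtain a density $F_i$ satisfying
(\ref{x.score}), a map $u_i:\R^n\to\R^N$ vanishing on $E_i^\perp$, and a map
$v_i:\R^r\to E_i$, such that
\[
\|u_i\|\leq C\sqrt n,\qquad\|v_i\|\leq\sqrt2,\qquad
\supp F_i\subseteq u_i\,(W^2\cap\SO(E_i))\,v_i .
\]

For a suitable $s=c/\sqrt n$, we can add to $s(u_1^T+u_2^T)$ a map into $E_5$
so as to get an isometry $\iota:\R^N\to E_1\oplus E_2\oplus E_5$.
By (\ref{x.conc}), the elements of $\SO(N)$ of trace greater than $N/2$ have
measure at most $e^{-cN^2}$. So $W\cap\SO(\iota\R^N)$ contains an element
$k=1-\iota b\iota^T$ with $\|b\|\leq2$ and $\tr b\geq N/2$.

For $g_i\in W^2\cap\SO(E_i)$, put $y_i=u_ig_iv_i$ and
$h=g_1^{-1}kg_2g_3g_4\in W^9$. Then $h$ preserves $E_3$, $E_4$ and
$E_1\oplus E_2\oplus E_5$, and $v_1^Thv_2=-s^2y_1^Tb\,y_2$. Hence
$UhV=Z(y_1,\dots,y_4)$, where
\[
U=-(s^2N)^{-1}v_1^T+8N^{-1/2}\tau(u_3+u_4),\qquad V=v_2+v_3+v_4 .
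\]
Both $U$ and $V$ have norm at most $C$. By Lemma~\ref{L.ball}, $UhV$ takes
every real value of norm at most $1/8$.

Do this in $\dim_\R\F$ of the five blocks. Multiply the matrices $U$ by $1$,
$i$, $j$, $k$ respectively (using only those units that lie in $\F$) and add
them; add the matrices $V$; and multiply together the elements $h$. The real
components of a matrix over $\F$ have norm at most that of the matrix. So,
after rescaling by an absolute constant, we have $U,V$ of norm at most $1/2$
such that $UgV$ takes every value over $\F$ of norm at most $\kappa$, as $g$
runs over the elements of $W^{36}$ that are trivial on the fifth block.

The Hermitian matrix
$\left(\begin{smallmatrix}1-UU^*&1/2\\1/2&1-V^*V\end{smallmatrix}\right)$
is positive. It is therefore the Gram matrix of a pair of maps $P_0,Q_0$ from
$\F^r$ into the $\F$-span of the fifth block. Then $P=U^*+P_0$ and $Q=V+Q_0$
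are isometries, and $P^*gQ=UgV+\frac12$.
\end{proof}

\section{Subgroups of $(AA^{-1})^m$.}\label{S.main}

An element $g$ supplied by Lemma~\ref{L.corner} sends vectors in the image of
$Q$ partly into the image of $P$, and partly to places that we do not
control. We shall cancel the second part by a word of length five. If exact
reflections in the two images were available, this would be one round of the
``oblivious amplitude amplification'' of \cite{BCCKS}. We have only
approximate reflections, and we compensate by adjusting the corner.

\begin{lemma}\label{L.amplify}
There are absolute constants $\delta>0$ and $\ell$ such that for all very
thick $W$, some subspace of dimension at least $\delta n$ is full
for $W^\ell$.
\end{lemma}
\begin{proof}
Take $\kappa,r,P,Q$ from Lemma~\ref{L.corner}. We claim that for any subspace
$L\subseteq\F^r$ with $\dim L\geq r/3$ there are $a\in G(\F^r)$, a
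skew-Hermitian $S$ with $\|S\|\leq\kappa/4$, and $L'\subseteq L$ with
$\dim L'\geq\frac13\dim L$, such that
\begin{equation}\label{x.iso}
1+P(a-1)P^*\in W^2,\qquad \Pi_{L'}S\,\Pi_{L'}=0,\qquad
(1-a)(\tfrac12+S)=1\ \text{ on }L' .
\end{equation}

The function $\sigma(\lambda)=(1-\lambda)^{-1}-\frac12$ is imaginary on the
unit circle and vanishes at $-1$. Let $I$ be the arc on which
$|\sigma|\leq\kappa/4$. Extend $\sigma|_I$ to an imaginary-valued Lipschitz
function $f$ on the circle, with $|f|\leq\kappa/4$ and
$f(\bar\lambda)=\overline{f(\lambda)}$. In an orthonormal basis beginning
with a basis of $L$, let $S_0$ consist of $\lfloor\frac12\dim L\rfloor$
diagonal blocks
$\frac\kappa8\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$
followed by zeros. As $r$ is even, $z=1-(\frac12+S_0)^{-1}$ lies in
$G(\F^r)$, and $f(z)=S_0$.

By Lemma~\ref{L.thick} there is an $a$ satisfying the first condition of
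(\ref{x.iso}), with $\|a-z\|_2^2=o(1)r$. Put $S=f(a)$. Lipschitz functions of
normal matrices are Lipschitz for $\|\cdot\|_2$, so $\|S-S_0\|_2^2=o(1)r$.
The spectral subspace $E$ of $a$ belonging to $I$ has codimension $o(1)r$, by
the Hoffman--Wielandt inequality, and the last identity of (\ref{x.iso})
holds on $E$. It remains to find a large totally isotropic subspace $L'$ for
the form $x^*Sx'$ on $L\cap E$. Over $\R$ or $\Hq$, every skew-Hermitian form
in dimension $d$ has one of dimension $\lfloor d/2\rfloor$. Over $\C$,
comparison with $S_0$ shows that the Hermitian form of $iS$ on $L\cap E$ has
at least $(\frac12-o(1))\dim L$ eigenvalues of each sign, which again
suffices. This proves the claim.

Apply the claim with $L=\F^r$ to get $a,S,L'$. Then apply it to $L'$, with
$Q$ in place of $P$, to get $b,S'$ and $\Sigma\subseteq L'$ with
$\dim\Sigma\geq r/9$. Write $\tilde a=1+P(a-1)P^*$,
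$\tilde b=1+Q(b-1)Q^*$ and $\Pi=\Pi_\Sigma$. For $J\in G(\Sigma)$ with
$\|J-1\|\leq\kappa$, the matrix
\[y=\tfrac12J+SJ\Pi+J\Pi S'^*\]
is within $\kappa$ of $\frac12$, so $y=P^*gQ$ for some $g\in W^{36}$.
Let $x\in\Sigma$. Since $\Pi S\Pi=\Pi S'\Pi=0$, we have
$yx=(\frac12+S)Jx$ and $y^*Jx=(\frac12+S')x$. So by (\ref{x.iso}),
\begin{align*}
\tilde a\,gQx&=gQx+P(a-1)yx=gQx-PJx,\\
g\tilde bg^{-1}(-PJx)&=-PJx-gQ(b-1)y^*Jx=gQx-PJx .
\end{align*}
Thus $w_J=g\tilde b^{-1}g^{-1}\tilde a\,g\in W^{112}$ sends $Qx$ to $-PJx$.
Consequently $w_1^{-1}w_J$ sends $Qx$ to $QJx$, for all $x\in\Sigma$.
Every element of $G(\Sigma)$ is a product of at most $C/\kappa$ such elements
$J$. Hence $Q\Sigma$ is full for a bounded power of $W$.
\end{proof}

We can now assemble the pieces.

\begin{theorem}\label{T.classical}
There is an absolute constant $C$ such that if $G$ is $\SO(n)$, $\SU(n)$ or
$\Sp(n)$, and $A\subseteq G$ has measure $\alpha>0$, then
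$G(V)\subseteq(AA^{-1})^C$ for some subspace $V$ with
\[\codim V\leq\frac{C\log(1/\alpha)}n .\]
\end{theorem}
\begin{proof}
If $\alpha>1/2$, then $A$ meets all of its translates, so $AA^{-1}=G$.
Otherwise put $K=2\log(1/\alpha)\geq1$, and replace $A$ by a compact subset
of measure at least $e^{-K}$. Then $W=AA^{-1}$ is $K$-thick.

There are absolute $\theta$ and $n_0$ such that if $n\geq n_0$ and
$K\leq\theta n^2$, Lemmas~\ref{L.amplify} and~\ref{L.full} put a group
$G(V_0)$ with $\dim V_0\geq cn$ inside a bounded power of $W$.
Lemma~\ref{L.grow} then gives the required $V$. If $n<n_0$ or $K>\theta n^2$,
then $n\leq CK/n$, and we may take $V=0$.
\end{proof}

\begin{theorem}\label{T.all}
There is an absolute constant $C$ such that if $G$ is a compact connected Lie
group with simple Lie algebra, and $A\subseteq G$ has measure $\alpha>0$,
then $(AA^{-1})^C$ contains a closed connected subgroup of codimension at
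most $C\log(1/\alpha)$.
\end{theorem}
\begin{proof}
As before, we may assume that $\alpha\leq1/2$ and that $A$ is compact. Taking
the preimage of $A$ in the universal cover, we may assume $G$ simply
connected. In the five exceptional groups the trivial subgroup will do. For
$\SU(n)$ and $\Sp(n)$, apply Theorem~\ref{T.classical}, noting that $G(V)$
has codimension at most $4n\codim V$.

For $\mathrm{Spin}(n)$, apply that theorem to the image of $A$ in $\SO(n)$.
If $\dim V\leq2$, the trivial subgroup again suffices. Otherwise the preimage
of $\SO(V)$ is connected and semisimple, and each of its elements lies in
$(AA^{-1})^C$ up to a central factor. Central factors disappear in
commutators, so by Got\^o's theorem this preimage lies in $(AA^{-1})^{4C}$.
\end{proof}

The bounds are of the right order, whatever fixed number $m$ of factors is
allowed. Let $U\subseteq\F^n$ have dimension $k\leq n/2$, and put
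\[A=\{g\in G:\|(g-1)\Pi_U\|\leq1/(2m)\}.\]
The isometries $U\to\F^n$ lie in the unit ball of a normed space of real
dimension at most $4nk$. They can therefore be covered by $(Cm)^{4nk}$ sets
of diameter $1/(2m)$, and it follows that $\mu(A)\geq(Cm)^{-4nk}$. Every
$h\in(AA^{-1})^m$ satisfies $|hx-x|\leq1$, hence
$\mathrm{Re}\,(x^*hx)\geq1/2$, for all unit vectors $x\in U$. So if $H$ is a
closed subgroup contained in $(AA^{-1})^m$, averaging over $H$ is injective
on $U$. Thus $H$ fixes a $k$-dimensional subspace pointwise, and has
codimension at least $cnk$.

\section{Consequences, open questions, and other work.}\label{S.remarks}

Since $\codim V$ is an integer, Theorem~\ref{T.classical} gives
$(AA^{-1})^C=G$ whenever $\alpha\geq e^{-cn}$. This is the range of the
diameter results of \cite{EKLM}. The theorem continues to give a subgroup
$G(V)$ with $\dim V\geq n/2$ down to $\alpha=e^{-cn^2}$. One cannot go
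further, since a small operator-norm ball about $1$ has measure at least
$e^{-Cn^2}$ and contains no nontrivial subgroup.

The theorem also describes large approximate subgroups. Suppose that
$A\subseteq G$ is compact, $1\in A=A^{-1}$, $\mu(A)=\alpha>0$ and
$\mu(A^3)\leq L\alpha$. Then $\mu(A^j)\leq L^{O_j(1)}\alpha$ for every $j$
\cite{Ta}. With $V$ as in Theorem~\ref{T.classical}, we get
\[\mu(A\,G(V))\leq L^C\mu(A).\]
Whether $g$ belongs to $A\,G(V)$ depends only on the restriction of $g$ to
$V^\perp$. So $A$ has relative measure at least $L^{-C}$ in a set defined by
a condition on the images of at most $Cn^{-1}\log(1/\alpha)$ vectors.
This corresponds to the results on approximate subgroups in \cite{KL}
and \cite{EKL}. For a fixed Lie group, the product theorem of de Saxc\'e
\cite{dS} and the inverse theorem of Machado \cite{Ma} relate small
approximate subgroups to closed subgroups; there the constants depend on the
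group.

The proofs in \cite{EKL}, \cite{KL} and \cite{EKLM} rest on
hypercontractivity and on the dimensions of irreducible representations.
Neither is used here. The price is a large exponent $C$, whereas for
$\mathrm{SL}_n(\F_q)$ the set $AA^{-1}AA^{-1}$ is already enough \cite{EKL}.

\begin{question}
Does Theorem~\ref{T.all} hold with $AA^{-1}AA^{-1}$ in place of
$(AA^{-1})^C$?
\end{question}

Inverses entered at the outset, in Lemma~\ref{L.thick}, and again in every
conjugation.

\begin{question}
Is there an absolute $C$ such that $A^C$ always contains a coset of a closed
subgroup of codimension at most $C\log(1/\alpha)$?
\end{question}

Our argument does not bear on the conjecture in $\F_2^n$, since the quadratic
term in Lemma~\ref{L.ball} comes from the noncommutativity of $G$. For that
problem, see Sanders \cite{Sa} and the recent improvements in \cite{Fe}
and \cite{HKL}.

\section{Appendix: Smoothing a set by a random projection.}\label{S.app}

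We prove Lemma~\ref{L.proj} by the energy method that Kaufman \cite{Ka} used
for Marstrand's projection theorem. We take $u$ Gaussian and $v$ uniform, and
let $\psi$ be a multiple of the density of $ugv$, for $g$ uniform in $B$.
The $L^2$ norm of this density is not known with any precision, so every
estimate must be made relative to it.

Fix a small $\eps>0$. We take $\gamma$ and $\theta$ small, and $N$ large, in
terms of $\eps$, and keep the hypotheses of Lemma~\ref{L.proj}. We shall
obtain its conclusion with $1+C\eps$ in place of $1+\eps$, which is
equivalent. Let $g,g'$ be uniform in $B$ and $v$ a uniform $n\times r$
isometry, all independent. Put
\[D=(g-g')v,\qquad S=D^TD,\qquad w=(\det S)^{-N/2}.\]
Since $0\leq S\leq4$, we have $w\geq2^{-Nr}$.

\begin{lemma}\label{L.energy}
$\E\,[\,w\,\|S^{-1}\|\,]\leq(\frac12+C\eps)\,\E\,w<\infty$.
\end{lemma}
\begin{proof}
Let $x$ be uniform on the unit sphere of a space of dimension at most $n$,
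and $\Pi$ an orthogonal projection of rank at least $n/4$. Then $|\Pi x|^2$
has a beta distribution, with parameters $a\geq n/8$ and $b\leq n/2-a$. So
for positive integers $p\leq n/16$,
\begin{equation}\label{x.beta}
\E\,|\Pi x|^{-2p}=\prod_{i=1}^p\frac{a+b-i}{a-i}\leq8^p .
\end{equation}

The element $h=g^{-1}g'$ has density at most $e^{\theta n^2}$ with respect to
Haar measure, and $S$ is the Gram matrix of the vectors $(1-h)v_j$, where the
$v_j$ are the columns of $v$. Hence
\[
\det S\geq\prod_{j=1}^r\operatorname{dist}
\bigl(hv_j,\ \operatorname{span}(v_1,\dots,v_r,hv_1,\dots,hv_{j-1})\bigr)^2 .
\]
If $h$ were Haar distributed, exposing the $hv_j$ in order and using
(\ref{x.beta}) would give $\E(\det S)^{-p}\leq8^{pr}$. As
$\|S^{-1}\|\leq4^r/\det S$, the second moment of $w\|S^{-1}\|$ would then be
at most $e^{CNr}$. In particular, the expectations in the lemma are finite.
By (\ref{x.conc}), the set where $\tr h>\eps n$ has Haar measure at most
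$e^{-c\eps^2n^2}$. By Cauchy--Schwarz, its contribution to
$\E[w\|S^{-1}\|]$ is at most
\[\exp(\theta n^2+CNr-c\eps^2n^2)\leq\eps\,2^{-Nr}\leq\eps\,\E\,w .\]

Now fix $h$ with $\tr h\leq\eps n$, and condition on $v_1,\dots,v_{r-1}$.
The last column $x$ is uniform on the unit sphere of their orthogonal
complement. On that complement consider the quadratic form
\[
q(x)=\operatorname{dist}\bigl((1-h)x,\
\operatorname{span}((1-h)v_1,\dots,(1-h)v_{r-1})\bigr)^2 .
\]
Then $w$ is a constant multiple of $q^{-N/2}$, and the last diagonal entry of
$S^{-1}$ is $1/q$. The eigenvalues of $q$ lie in $[0,4]$, and its trace is at
least $2n-2\tr h-8r\geq(2-3\eps)n$. So (\ref{x.conc}) gives
$\Prob(q<2-4\eps)\leq e^{-c\eps^2n}$. Also, at least $n/4$ of the eigenvalues
are at least $1/2$, so $\E\,q^{-N-2}\leq16^{N+2}$ by (\ref{x.beta}).
Put $\lambda=(2-4\eps)^{-1}$. Cauchy--Schwarz and the bound
$q^{-N/2}\geq2^{-N}$ now give, for small $\gamma$,
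\[
\E_x\bigl[q^{-N/2}(q^{-1}-\lambda)_+\bigr]
\leq e^{-c\eps^2n}\,\E_x\,q^{-N/2}.
\]

Both $w$ and the law of $v$ are unchanged when $v$ is multiplied on the right
by an orthogonal matrix. So for every unit vector $e\in\R^r$,
\[\E_v\bigl[w\,(e^TS^{-1}e-\lambda)_+\bigr]\leq e^{-c\eps^2n}\,\E_v\,w .\]
Take an $\eps$-net of at most $(3/\eps)^r$ unit vectors $e$. The maximum of
$e^TS^{-1}e$ over the net is at least $(1-2\eps)\|S^{-1}\|$, and
$(3/\eps)^r\exp(-c\eps^2n)\leq\eps$. Summing over the net, we get
$\E_v[w\|S^{-1}\|]\leq(1-2\eps)^{-1}(\lambda+\eps)\,\E_v\,w$.
Integration over $h$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L.proj}]
Let $u$ and $\Gamma$ be standard Gaussian matrices of sizes $N\times n$ and
$N\times r$, independent of everything else. By (\ref{x.norms}),
$\E\|\Gamma\|^2\leq(1+\eps)N$ and $\E\|u\|^2\leq5n$. Write
$\beta=(2\pi)^{-Nr/2}$. For fixed $u,v$, let
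$\phi(\xi)=\E_g\exp(i\langle\xi,ugv\rangle)$. Then
\[\E_u|\phi(\xi)|^2=\E_{g,g'}\exp(-\tfrac12\tr\xi S\xi^T),\]
and the exponential on the right is $w/\beta$ times the density of
$\Gamma S^{-1/2}$. By Lemma~\ref{L.energy} and Plancherel's theorem, for
almost all $(u,v)$ the matrix $ugv$ has a density $f\in H^1(M)$, supported in
$uBv$. As $|\hat f|=\beta|\phi|$, we have
\begin{equation}\label{x.freq}
\E\int f^2=\beta\,\E\,w,\qquad
\E\int\|\xi\|^2|\hat f|^2\leq\beta(1+\eps)N\,\E\,[\,w\|S^{-1}\|\,].
\end{equation}

To treat the other half of $\mathcal E(f)$, together with the norm of $u$,
let $p_t$ be the centered Gaussian density on $M$ with covariance $t$ times
the identity, and put
\[\Theta(u)=\|u(g+g')v/2\|^2+\eps N\|u\|^2/n .\]
Whenever $f\in L^2$, we have
\[
\int(\|y\|^2+\eps N\|u\|^2/n)\,f^2
=\lim_{t\to0}\E_{g,g'}[\,p_t(uD)\,\Theta(u)\,].
\]
Fix $g,g',v$. The law of $u$, weighted by $p_t(uD)$, has total mass
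$\beta\det(t+S)^{-N/2}\leq\beta w$, and is a multiple of a centered Gaussian
measure with covariance at most the identity. Since $\Theta$ is convex and
nonnegative, it follows that
$\E_u[p_t(uD)\Theta(u)]\leq\beta w\,\E_u\Theta(u)$.

The Gram matrix of $(g+g')v/2$ is $1-S/4$. Because $1-s/4\leq1/s$ for all
$s>0$, its norm is at most $\|S^{-1}\|$. Hence
$\E_u\Theta(u)\leq(1+\eps)N\|S^{-1}\|+5\eps N$. Combining this with Fatou's
lemma, (\ref{x.freq}) and Lemma~\ref{L.energy}, we find
\[
\E\Bigl[\mathcal E(f)+\frac{\eps N\|u\|^2}n\int f^2\Bigr]
\leq(1+C\eps)N\ \E\int f^2 .
\]
So some pair $(u,v)$ satisfies the same inequality without the expectations.
For that pair, $\|u\|^2\leq Cn/\eps$, and $\psi=f/(\int f^2)^{1/2}$ has
$\mathcal E(\psi)\leq(1+C\eps)N$.
\end{proof}

\end{document}
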